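# Equilibrium Points Beyond the Contraction Threshold: A PCP Theorem for PPAD

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a saddle point problem with decision-dependent data, repeated retraining converges to an equilibrium point when a sensitivity ratio $\rho$ is below one. We determine, up to an absolute constant, how closely equilibrium can be approached in polynomial time when $\rho>1$. A classical anchored iteration brings the retraining residual down to about $1-1/\rho$ times the diameter of the decision set. We prove that improving on this by a certain constant factor is PPAD-hard, even for a quadratic payoff, box constraints and an affine distribution shift. The main step is a PCP theorem for PPAD: there are constants $\eta,\delta>0$ for which it is PPAD-hard to satisfy all but a $\delta$ fraction of the gates of a generalized circuit to accuracy $\eta$. This proves the conjecture of Babichenko, Papadimitriou and Rubinstein in its polynomial-time form. The proof is a gap amplification for fixed point problems, built from a real-valued error-correcting code and fault-tolerant circuits.

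## 1 Introduction

When data respond to decisions, a stochastic saddle point problem takes the form

$$
\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\ \mathbb E_{w\sim D(x,y)}[\phi(x,y,w)], \tag{1}
$$

where $D$ is a distributional map. Write $z=(x,y)$ and $\mathcal Z=\mathcal X\times\mathcal Y$. Let $H(z)$ be the saddle point obtained by freezing the distribution at $D(z)$. Wood and Dall'Anese [1] call the fixed points of this retraining map *equilibrium points*. They show that such points exist under mild conditions. They also show that $H$ is Lipschitz with an explicit constant $\rho$, and their algorithms require $\rho<1$.

For $\rho>1$, equilibrium points still exist, and one would like to compute them at least roughly. The natural measure of error is the residual $\|z-H(z)\|$ relative to the diameter $D_{\mathcal Z}$. On a box, a small constant relative residual means that most coordinates are nearly unchanged by retraining.

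Known hardness proofs for affine models do not reach this regime, because they break down when a few coordinates may be wrong. Whether they can be made robust is the *PCP-for-PPAD conjecture* [2]. We prove that they can.

*Notation.* We write $\|\cdot\|$ for the Euclidean or spectral norm, and $\Pi$ for coordinatewise truncation to $[0,1]$. The letter $C$ denotes absolute constants that may change from line to line.

### 1.1 Motivation

#### 1.1.1 Pricing in competitive markets

In the charging market of [1], two providers set bounded prices in many zones. Payoffs are quadratic, and mean demand is affine in the prices. If demand is too elastic for retraining to contract, the providers might settle for prices that are nearly stable in almost all zones. Our result shows that even this goal is intractable in the worst case.

#### 1.1.2 Games with many players

The corresponding relaxation of Nash equilibrium asks that almost every player be almost best responding. Babichenko, Papadimitriou and Rubinstein [2] asked whether such a profile can be found efficiently. We show that the problem is PPAD-hard even when each player has two actions and a bounded number of neighbors.

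### 1.2 Related Works

*Decision-Dependent Distributions.* Convergence for $\rho<1$ is established in [3] for minimization and in [1] for saddle point problems. Anagnostides et al. [4] prove PPAD-hardness for $\rho>1$ with affine shifts on a cube. Relative to the size of the cube, their accuracy tends to zero with the dimension. Farina and Perdomo [5] avoid this hardness by deploying random mixtures of decisions. The bound $(1-1/\rho)D_{\mathcal Z}$ for a single decision goes back to Goebel [6], and Diakonikolas [7] studies it algorithmically.

*Hardness of Approximate Equilibria.* Generalized circuits underlie the PPAD-hardness of Nash equilibria [8, 9]. Rubinstein [10] proved hardness for constant accuracy at *every* gate, and Deligkas et al. [11] sharpened this through the Pure-Circuit problem. Rubinstein [12] also proved hardness for constant mean-square error when the map is computed by a general circuit. That result allows no errors inside the circuit.

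The conjecture of [2] allows a constant fraction of all gates to fail. It was originally stated with a reduction of quasilinear size. Its polynomial-time form is the hypothesis used in [13] for Fisher markets.

*PCPs and Fault Tolerance.* We follow the outline of Dinur's proof of the PCP theorem [14], which alternates degree reduction with amplification along lazy expander walks. Computation on encoded data in the presence of faults is studied in [15, 16]. We use the low-degree test of [17] and a sequence of polynomials of the kind introduced in [18, 19].

### 1.3 Contributions

*(1) A PCP Theorem for PPAD.* We prove that approximately solving all but a constant fraction of the equations of a sparse system $z=\Pi(Az+b)$ is PPAD-hard (Theorem 2.2). The same follows for generalized circuits and polymatrix games (Corollary 2.4). The reduction has polynomial size. We do not obtain the quasilinear size asked for in [2].

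*(2) Optimal Accuracy for Equilibrium Points.* For every $\rho>1$, the smallest residual that can be guaranteed in polynomial time is of order $(1-1/\rho)D_{\mathcal Z}$, unless all of PPAD is solvable in polynomial time (Theorem 2.3).

*Connection to Related Works.* A classical PCP only checks a proof. In a total search problem, every variable must be computed from the others, and continuity forces the circuit to admit undecided values.

We therefore replace Dinur's consistency checks by a network that computes and averages opinions. Each link carries $k$ opinions in a real-valued code, related to the Kashin representations of [20]. Changing one opinion requires corrupting about a $k^{-3/4}$ fraction of the link, against $1/k$ without coding. The nodes are implemented with only a polylogarithmic loss, which leaves a net gain. Purification, and the use of sorting networks on unary numbers, are taken from [11].

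*Organization.* Section 2 states the main theorem and derives its consequences. Section 3 reduces weighted circuits to affine systems. Section 4 constructs the fault-tolerant nodes. Section 5 amplifies the gap and completes the proof.

## 2 The Equilibrium Problem

We work under the hypotheses of [1].

**Assumption 1** (***Regularity***). The sets $\mathcal X,\mathcal Y$ are compact and convex. The payoff $\phi$ is continuously differentiable and $\gamma$-strongly-convex-strongly-concave in $z$. The map $\psi=(\nabla_x\phi,-\nabla_y\phi)$ is $L$-Lipschitz in $z$ and in $w$. The map $D$ is $\varepsilon$-Lipschitz in the Wasserstein-1 distance.

By [1], the map $H:\mathcal Z\to\mathcal Z$ is then $\rho$-Lipschitz with $\rho=\varepsilon L/\gamma$. We first recall what can be achieved [6, 7].

**Proposition 2.1** (***Anchored Retraining***). *Let Assumption 1 hold with $\rho\ge1$, and let $\tau\in(0,1/2)$. Then $O(\tau^{-1}\log\tau^{-1})$ evaluations of $H$ give a point with $\|z-H(z)\|\le(1-1/\rho+2\tau)D_{\mathcal Z}$.*

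*Proof.* Put $\beta=(1-\tau)/\rho$ and $z_{t+1}=(1-\beta)z_0+\beta H(z_t)$. This iteration contracts by the factor $1-\tau$. Hence
$$\|z_t-H(z_t)\|\le\|z_t-z_{t+1}\|+(1-\beta)D_{\mathcal Z}\le\big((1-\tau)^t+1-1/\rho+\tau\big)D_{\mathcal Z}.\qquad\square$$

### 2.1 Sparse Affine Systems

**Definition 1** (***Sparse System***). A *$d$-sparse system* is a map $G(z)=\Pi(Az+b)$ on $[0,1]^n$ with two properties. Every row and column of $A$ has at most $d$ nonzero entries, and all entries of $A$ and $b$ are multiples of $1/d$ in $[-2,2]$. A point $z\in[0,1]^n$ is an *$(\eta,\delta)$-solution* if $|z_i-G_i(z)|\le\eta$ for all but at most $\delta n$ indices $i$.

Solutions exist by Brouwer's theorem. The following is our main result.

**Theorem 2.2** (***PCP Theorem for PPAD***). *There are absolute constants $d\in\mathbb N$ and $\eta,\delta>0$ such that finding an $(\eta,\delta)$-solution of a $d$-sparse system is PPAD-hard.*

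The proof occupies Sections 3–5.

### 2.2 Hardness of Approximate Equilibrium Points

Consider the quadratic payoff and location family

$$
\phi(x,y,w)=\tfrac12\|x\|^2-\tfrac12\|y\|^2-\langle w_1,x\rangle+\langle w_2,y\rangle,\qquad w=(w_1,w_2)\overset d=w_0+Bz+\bar w, \tag{2}
$$

where $\mathcal X=\mathcal Y=[0,1]^n$ and $w_0$ has mean zero. Assumption 1 holds with $\gamma=L=1$ and $\varepsilon=\|B\|$, and $H(z)=\Pi(Bz+\bar w)$.

**Theorem 2.3** (***Optimal Accuracy***). *There is an absolute constant $c>0$ such that the following is PPAD-hard for every rational $\rho>1$. Given $B$ and $\bar w$ in (2) with $\|B\|\le\rho$, find $z\in\mathcal Z$ with*
$$\|z-H(z)\|\le c\,(1-1/\rho)\,D_{\mathcal Z}.$$

*Proof.* Let $G(z)=\Pi(Az+b)$ consist of two disjoint copies of a system from Theorem 2.2, so that $\|A\|\le2d$. Put
$$\lambda=\frac{1-1/\rho}{2d},\qquad B=(1-\lambda)I+\lambda A,\qquad \bar w=\lambda b.$$
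Then $\|B\|\le2-1/\rho\le\rho$.

With $F(z)=z-Az-b$, we have $H(z)=\Pi(z-\lambda F(z))$ and $G(z)=\Pi(z-F(z))$. Since $\lambda\le1$, it follows that $|z_i-H_i(z)|\ge\lambda|z_i-G_i(z)|$ for every $i$.

Take $c=\eta\sqrt\delta/(2d)$. A point as in the statement then satisfies $\|z-G(z)\|^2\le2n\eta^2\delta$. One of its two halves is therefore an $(\eta,\delta)$-solution. $\square$

A *generalized circuit* [9] is a circuit on values in $[0,1]$ that may contain cycles. Its gates include constants, copies, scalings by numbers in $[0,1]$, and truncated sums and differences.

**Corollary 2.4** (***Circuits and Games***). *For some constants $\eta',\delta'>0$, both of the following problems are PPAD-hard.*

1. *Satisfy all but a $\delta'$ fraction of the gates of a generalized circuit up to additive error $\eta'$.*
2. *In a two-action polymatrix game of bounded degree with payoffs in $[0,1]$, find a mixed profile in which all but a $\delta'$ fraction of the players have regret at most $\eta'$.*

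*Proof.* For the first problem, fix $r$ with $2^r\ge2d+2$. Compute separately the sums of the positive and of the negative terms of $2^{-r}(Az+b)_i$, in absolute value. Subtract them, double the result $r$ times, and call the last node $z_i$. This uses a bounded number of gates per coordinate. If all of them hold up to $\eta'$, then $|z_i-G_i(z)|\le C\eta'$.

For the second problem we use the gadget of [8]. Player $i$ plays action 1 with probability $z_i$ and receives 1 for matching player $i'$. Player $i'$ receives $(Az+b)_i$ for action 1 and $z_i$ for action 0.

Suppose both have regret at most $\eta/4$. If $(Az+b)_i>z_i+\eta$, then $i'$ plays 1 with probability at least $3/4$, and so $z_i\ge1-\eta/2$. The opposite case is symmetric. In all cases $|z_i-G_i(z)|\le\eta$. Rescaling the payoffs changes only the constants. $\square$

## 3 Weighted Pure Circuits

The proof of Theorem 2.2 passes back and forth between sparse systems and the following circuits.

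**Definition 2** (***Pure Circuit***). Wires take values in $\{0,1,\bot\}$, and each wire is the output of exactly one gate. Cycles are allowed. There are two kinds of gates.

- A logic gate is a constant, COPY, NOT, AND or OR, with at most two inputs. It requires the output to be $b$ whenever all Boolean completions of the inputs evaluate to $b$.
- A PURIFY gate has one input and two outputs. It requires at least one output to be Boolean. If the input is Boolean, it requires both outputs to equal the input.

In a *weighted* circuit every gate has a positive weight. The *fan-out* of a wire is the number of gate inputs that it feeds.

We use two known results in this section.

- Satisfying all gates of a pure circuit is PPAD-hard [11].
- There is an absolute constant $d_0$ such that, for every $m$, one can construct in polynomial time a $d_0$-regular multigraph on $m$ vertices whose symmetric walk matrix has norm at most $1/2$ on vectors of mean zero. Such a graph is a fixed power of a lazy version of the expanders in [14, Section 2].

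**Lemma 3.1** (***Fan-Out Reduction***). *Consider a weighted circuit with $n\ge2$ gates and total weight $W$. By inserting COPY gates, one obtains a circuit of fan-out at most two and total weight $O(W\log n)$. Restricting any assignment to the original wires does not increase the violated weight.*

*Proof.* Connect each wire to its readers through a balanced binary tree of COPY gates. Give each new gate the total weight of the readers below it. Each level of these trees has total weight at most $2W$.

Satisfied COPY gates preserve Boolean values, and replacing an input by $\bot$ only weakens the requirement of a gate. Hence an original gate can be violated after restriction only if it was already violated, or if a COPY gate above it was. $\square$

**Lemma 3.2** (***From Circuits to Systems***). *There are absolute constants $d,\eta,C_0$ with the following property. From a circuit of fan-out at most two, with integer weights of total $W$, one can construct a $d$-sparse system with at most $C_0W$ variables. For every $\delta$, each $(\eta,\delta)$-solution yields an assignment that violates weight at most $C_0\delta W$. The construction and the decoding take time polynomial in $W$ and the input length.*

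*Proof.* Give each wire $w$ an affine *drive* $s_w$, which is a function of the inputs $x,y$ of its gate:

| Gate | $0$, $1$ | COPY | NOT | AND | OR | PURIFY |
|---|---|---|---|---|---|---|
| Drive | $-1$, $1$ | $x-\frac12$ | $\frac12-x$ | $x+y-\frac32$ | $x+y-\frac12$ | $x-0.3$ and $x-0.7$ |

Decode a number in $[0,0.1]$ as $0$, a number in $[0.9,1]$ as $1$, and any other number as $\bot$. By inspection, real values $\bar z_w$ satisfy a gate after decoding provided each of its outputs obeys

$$
s_w(\bar z)\ge0.2\ \Rightarrow\ \bar z_w\ge0.9,\qquad s_w(\bar z)\le-0.2\ \Rightarrow\ \bar z_w\le0.1. \tag{3}
$$

Join two wires if one is an input of the gate that produces the other. This graph has degree at most 6. Let $\mathrm{wt}(w)$ be the weight of the gate that produces $w$, and put
$$m_w=\Big\lceil\max_{w'}\ \mathrm{wt}(w')\,12^{-\operatorname{dist}(w,w')}\Big\rceil .$$
Then $\sum_wm_w\le6W$, and the values of $m_w$ at adjacent wires differ by a factor of at most 12.

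Replace $w$ by a *cloud* of $m_w$ variables, equipped with an expander walk matrix $M$. Assign to its members, cyclically, members of each input cloud. Let $s_i$ be the drive $s_w$ evaluated at the variables assigned to $i$. For a small rational absolute constant $\alpha$, define
$$G_i(z)=\Pi\big((Mz)_i+\alpha s_i\big).$$
This system is $d$-sparse for an absolute constant $d$. Set $\eta=\alpha^2/2$.

Given an $(\eta,\delta)$-solution, let $\bar z_w$ be its mean over the cloud of $w$. Call a cloud *good* if at most an $\alpha^4/2$ fraction of its variables have residual above $\eta$. Write $|\cdot|_2$ for the root mean square over a cloud. On a good cloud $|z-G(z)|_2\le\alpha^2$. Also $|G_i(z)-(Mz)_i|\le2\alpha$ for every $i$. Therefore $|z-Mz|_2\le3\alpha$, and expansion gives $|z-\bar z_w|_2\le6\alpha$.

Suppose that the clouds of $w$ and of its inputs are good. Their sizes are comparable, so $|s-s_w(\bar z)|_2\le C\alpha$. Assume that $s_w(\bar z)\ge0.2$ and $\bar z_w<0.9$. By Chebyshev's inequality, at most a $C\alpha^2$ fraction of the cloud has $(Mz)_i>0.95$. Elsewhere the truncation at 1 is inactive. Averaging over the cloud gives
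$$\alpha^2\ \ge\ \operatorname{mean}(G(z)-z)\ =\ \operatorname{mean}(G(z)-Mz)\ \ge\ 0.2\alpha-C\alpha^2,$$
which is false for small $\alpha$. The other implication in (3) is symmetric.

The bad clouds have total size at most $12\alpha^{-4}\delta W$. The gates that produce or read a wire $w$ have total weight at most $25m_w$. This bounds the violated weight. $\square$

## 4 Fault-Tolerant Computation

Fix a map $f:\{0,1\}^N\to\{0,1\}^{N'}$ that has a Boolean circuit of fan-in two and depth at most $\Delta$. Here $N,N'\le2^\Delta$ are powers of two, and $\Delta$ exceeds a large absolute constant. In this section "poly" means $\Delta^{O(1)}$ with an absolute exponent.

We build an acyclic pure circuit with free input wires $w_1,\dots,w_N$. Its internal violations will be no more harmful than a comparable fraction of wrong inputs and outputs. It may be very large, because $\Delta$ will be a constant.

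### 4.1 Randomized Programs

**Definition 3** (***Program***). A *program* has poly rounds. Each round first tosses poly fair coins and then runs a fixed number, at most $2^{\rm poly}$, of *cells*. A cell is an acyclic pure circuit with poly gates that reads input wires and wires of earlier rounds. Its gates and wiring may depend on all coins tossed so far.

We unfold a program into a deterministic circuit. There is one instance of round $j$ for each outcome of the coins of rounds $1,\dots,j$. It reads from the instances that correspond to prefixes of this outcome. If all instances of round $j$ together contain $n_j$ cells, each of their gates has weight $1/n_j$. The circuit has $2^{\rm poly}$ gates and total weight poly.

Fix any assignment to this circuit, and let $\mu$ be its violated weight. Choosing the coins at random turns the wires of the program into random variables. Call a cell *faulty* if it contains a violated gate. Two facts are immediate.

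- The wires of a round are independent of the coins of later rounds.
- A uniformly random cell of a given round is faulty with probability at most $\mu$.

Call a quantity *small* if it is at most ${\rm poly}\cdot(\mu+2^{-\Delta^2})$.

**Proposition 4.1** (***Robust Evaluation***). *There is a program with outputs $o_1,\dots,o_{N'}$ and the following property. For every assignment there is a random word $\xi\in\{0,1\}^N$, determined by the coins, such that*
$$\mathbb P[w_i\ne\bot\text{ and }\xi_i\ne w_i]\qquad\text{and}\qquad\mathbb P[o_{i'}\ne f_{i'}(\xi)]$$
*are small. Here $i$ and $i'$ are uniformly random indices.*

We need the following test.

**Lemma 4.2** (***Low-Degree Test*** [17]). *Let $q\ge2j+4$ be prime, and let $T:\mathbb F_q^m\to\mathbb F_q$. Polynomials of total degree at most $j$ satisfy*
$$\sum_{i=0}^{j+1}(-1)^i\binom{j+1}{i}T(u+ih)=0\qquad\text{for all }u,h. \tag{4}$$
*If $T$ has relative distance at least $e$ from all such polynomials, then (4) fails for uniform $u,h$ with probability at least $\frac12\min\{e,(j+2)^{-2}\}$.*

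*Proof of Proposition 4.1.* All polynomials below have $O(\Delta)$ variables and total degree at most $K=C\Delta^2$. Fix a prime $q\ge2K+4$ with $q=O(K)$. Write $\mathbb F=\mathbb F_q$ and $\theta=1/(10q)$.

Random field elements are generated from coins to within total variation distance $2^{-\Delta^2}$. This changes all probabilities by small amounts, so we treat these elements as uniform. All cells of a round share the same coins.

A *table* $T$ has one group of $\lceil\log_2q\rceil$ wires for each point of $\mathbb F^j$. A Boolean group denotes a residue modulo $q$. A group that contains $\bot$ counts as different from every field element. We use two subroutines.

*Cleaning.* Pass a wire through $\Delta^2$ PURIFY gates in successive rounds. After each gate, a fresh coin chooses which output continues. If none of these gates is violated, a Boolean value is preserved. The probability that none is violated and the result is $\bot$ is at most $2^{-\Delta^2}$.

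*Reading.* To compute $\mathrm{Read}(T,u)$, draw an odd number $C\Delta^2+O(1)$ of fresh directions $h$. For each direction, solve (4) with $j=K$ for $T(u)$, using the entries $T(u+ih)$ with $1\le i\le K+1$. Write each result as an integer in $[0,q-1]$. Take the bitwise majority with a monotone circuit.

Suppose that $T$ is within distance $\theta$ of a polynomial $Q$ of degree at most $K$. Each queried point is uniform, so a direction meets only correct entries with probability at least $0.9$. With probability at least $1-2^{-\Delta^2}$, more than half of the directions do so. A satisfied monotone majority circuit outputs $b$ whenever more than half of its inputs equal $b$, even if the others are $\bot$. On this event, a cell that is not faulty obtains $Q(u)$.

**Step 1: Encoding the input.** Index the inputs by $\{0,1\}^r$, where $N=2^r$. For each level $j=0,\dots,r$ and each *block* $B\in\{0,1\}^{r-j}$, we build a table $T_B$ on $\mathbb F^j$. At level zero, $T_i$ is the cleaned wire $w_i$, viewed as a field element. Level $j+1$ is obtained from level $j$ in three stages.

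1. For each block $B$ of level $j$, one cell runs poly independent trials of the test (4) on $T_B$. It outputs a flag $\chi_B$, which is 1 if all trials pass. We use enough trials that a table at distance $\theta/2$ or more from degree $j$ passes with probability at most $2^{-\Delta^2}$.
2. For each block $B$ of level $j+1$ and each $(u,s)\in\mathbb F^j\times\mathbb F$, one cell computes
$$(1-s)\big[\chi_{0B}\wedge\mathrm{Read}(T_{0B},u)\big]+s\big[\chi_{1B}\wedge\mathrm{Read}(T_{1B},u)\big].$$
The conjunctions are bitwise, so a zero flag produces the Boolean zero regardless of what was read.
3. All resulting wires are cleaned. They form $T_B$.

Let $p_B$ be a polynomial nearest to $T_B$ among those whose degree is at most the level of $B$. For a block of positive level, define
$$p_B^*(u,s)=(1-s)\chi_{0B}\,p_{0B}(u)+s\,\chi_{1B}\,p_{1B}(u),$$
where a flag $\bot$ is taken to be 0. At level zero, put $p_i^*=w_i$ if $w_i$ is Boolean, and $p_i^*=p_i$ otherwise.

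In the next four claims, $B$ is a uniformly random block of a fixed level.

(a) *The expected fraction of entries of $T_B$ that contain $\bot$ is small.* This follows from the cleaning stage alone.

(b) *Except with small probability, either $\chi_B=0$, or $\chi_B=1$ and $\operatorname{dist}(T_B,p_B)\le\theta$.* By (a), we may assume that at most a $\theta/2$ fraction of the entries contain $\bot$ and that the test queries none of them. We may also assume that the test cell is not faulty. Then $\chi_B$ is the true result of the test on the table obtained by replacing these entries by zero. That table was fixed before the test coins were tossed. If $\operatorname{dist}(T_B,p_B)>\theta$, it is at distance at least $\theta/2$ from every polynomial of the tested degree.

(c) *The expectation of $\operatorname{dist}(T_B,p_B^*)$ is small.* At level zero this follows from cleaning. At a positive level, apply (b) to both children. Outside the exceptional events, an entry of $T_B$ can differ from $p_B^*$ in only two ways. Either a cell that computes or cleans it is faulty, or a reading of a $\theta$-close table fails. Both events have small probability for a random entry.

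(d) *Except with small probability, $p_B=p_B^*$ and, below the top level, $\chi_B=1$.* Distinct polynomials of degree at most $K$ disagree on more than half of the points. Thus $p_B\ne p_B^*$ forces $\operatorname{dist}(T_B,p_B^*)\ge1/4$. Also $\chi_B=1$ unless the test cell is faulty or queries an entry that differs from $p_B^*$. Now use (c).

These bounds involve no induction on the level, so the polynomial factors do not compound.

Let $p$ be the polynomial $p_B$ of the top block, and put $\xi_i=p(i)^{q-1}\in\{0,1\}$. Apply (d) to the $r+1$ blocks that contain a random index $i$. Except with small probability, $p(i)=p_i^*$. This proves the first assertion. By (c), the top table is within distance $\theta$ of $p$ except with small probability.

**Step 2: Computing on the encoding.** To *linearize* a polynomial $Q$, replace it by $(1-u_s)Q|_{u_s=0}+u_sQ|_{u_s=1}$ for each variable $u_s$ in turn. This preserves its values on the Boolean cube, and each replacement raises the degree by at most one.

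First linearize $p$. Then multiply by this multilinear polynomial and linearize again, $q-2$ times in all. The result is the multilinear extension $\tilde\xi$ of $\xi$.

Write every output of $f$ as a complete binary NAND tree of a common depth $O(\Delta)$, with literals or constants at the leaves. Index a leaf by a Boolean string $u$ that lists the output and the path to the leaf. The value of the leaf is then
$$\alpha(u)+\beta(u)\,\tilde\xi(\pi(u)),$$
where $\alpha$, $\beta$ and the coordinates of $\pi$ are fixed multilinear polynomials. This polynomial has degree $O(\Delta^2)$, and we linearize it. For each level of the trees, pass from $Q$ to $1-Q(\cdot,0)Q(\cdot,1)$ and linearize again.

We have described a sequence $Q_0=p,Q_1,\dots,Q_J$ with $J={\rm poly}$, where $Q_J$ equals $f(\xi)$ on the Boolean cube. Each value $Q_j(u)$ is obtained by $O(1)$ field operations from at most two values of earlier polynomials. The query points and constants depend only on $j$, $u$ and $f$.

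The program computes one table for each $Q_j$, with one cell per entry, and uses Read to access earlier tables. In a last round, one cell per output reads the table of $Q_J$.

Consider the event that all tables before the $j$th are within distance $\theta$ of their polynomials. The expected distance of the $j$th table from $Q_j$, restricted to this event, is small. Apply Markov's inequality and sum over the first index at which closeness fails. All tables are then $\theta$-close except with small probability. The guarantee for Read gives the second assertion. $\square$

### 4.2 Averaging over the Coins

The unfolded program has one set of outputs for each outcome of the coins. We now merge these sets. Partition the outputs into *bundles* of $M$ wires. The *density* of a Boolean bundle is its fraction of ones.

**Lemma 4.3** (***Node Circuit***). *There is an absolute integer $c_0$ such that the following holds with $\ell=\Delta^{c_0}$. There is an acyclic circuit of fan-out at most two, with rational weights of total 1, that has $N$ input wires and $N'$ output wires. None of its gates reads an output wire. For every assignment that violates weight $\mu$, there is a random word $\xi\in\{0,1\}^N$ with two properties.*

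1. *The expected number of indices with $w_i\ne\bot$ and $\xi_i\ne w_i$ is at most $\ell\mu N+1$.*
2. *There are numbers $e_B\ge0$, with average at most $\ell\mu$ over the output bundles $B$, such that every Boolean completion of $B$ has density within $e_B+\ell/M$ of the expected density of $f(\xi)$ on $B$.*

*Proof.* Start from Proposition 4.1 and eliminate the coins one at a time, from last to first. Consider the $j$th coin, an outcome of the earlier coins, and a bundle. Feed the two versions of this bundle into a sorting network on $2M$ wires, and keep every second output. We use Batcher's network [21], which has $O(M\log^2M)$ comparators, each made of an AND gate and an OR gate. Give each gate weight $1/(2^{j-1}N')$. The total added weight is poly.

Suppose that one such network has $n_1$ inputs equal to 1 and contains $v$ violated gates. Compare it with the exact Boolean run in which all other inputs are 0. Count the wires that are 1 in the exact run but not in the assignment. A satisfied comparator does not increase this count, and each violated gate increases it by at most one. Hence at least $(n_1-1)/2-v$ of the kept wires equal 1. The same argument applies to zeros.

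Now sum over the coins. The fraction of ones in a final bundle is at least the expected fraction of ones of $o$ on that bundle, minus ${\rm poly}/M$, minus a term due to violations. By the choice of weights, the average of this last term over the bundles is at most the violated weight. The same holds for zeros. The two bounds confine the density of every completion.

Since $N,N'\le2^\Delta$, Proposition 4.1 bounds the expected numbers of wrong inputs and outputs by ${\rm poly}\cdot\mu N+1$ and ${\rm poly}\cdot\mu N'+1$. Let $n_B$ be the expected number of wrong outputs in $B$. Then

$$
n_B\le1+(n_B-1)_+,\qquad\sum_B(n_B-1)_+\le\Big(\sum_Bn_B-1\Big)_+ . \tag{5}
$$

This proves both properties with poly in place of $\ell$. Finally, apply Lemma 3.1, including to the input wires, and normalize the weights. The circuit has $2^{\rm poly}$ gates, so this loses one more factor poly. $\square$

### 4.3 Cables

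Averaging would destroy an ordinary error-correcting code. We therefore connect the node circuits through a code whose decoder is linear, up to a final truncation.

Let $k$ be a power of 16. Fix a list of $k^4$ vectors $a\in\{\pm1\}^k$ whose coordinates are unbiased and four-wise independent. For example, take one bit of each value of a polynomial of degree at most three over $\mathbb F_k$.

A *cable of width $k$* has one bundle of $k^2$ wires for each $a$, and so $k^6$ wires in all. For a Boolean word $w$ on the cable, let $\bar w_a\in[-1,1]$ be twice the density of bundle $a$, minus one. Put
$$\Lambda\bar w=k^{3/4}\,\mathbb E_a[\bar w_a\,a],\qquad\mathrm{Dec}(w)=\Pi(\Lambda\bar w).$$

For $x\in[0,1]^k$, let $\mathrm{Enc}(x)$ be the word with sorted bundles defined as follows. Its value $\bar w_a$ is the truncation of $k^{-3/4}\langle a,x\rangle$ to $[-1,1]$, rounded down to an available value. Then

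$$
\|\Lambda\bar w\|_\infty\le k^{3/4}\,\mathbb E_a|\bar w_a|,\qquad\big\|\Lambda\overline{\mathrm{Enc}(x)}-x\big\|_\infty\le5k^{-1/4}. \tag{6}
$$

The first inequality is immediate and holds for every real vector $\bar w$. For the second, note that $\mathbb E_a[\langle a,x\rangle a]=x$. Truncation contributes at most $k^{-9/4}\,\mathbb E_a\langle a,x\rangle^4\le3k^{-1/4}$, and rounding contributes at most $2k^{-5/4}$.

A *network* is a directed multigraph whose edges are cables. At each node the incoming cables have a common width, and so do the outgoing cables. In-degrees and out-degrees are powers of two. A node has a *rule* $h$ that maps the vectors on its incoming cables to vectors on its outgoing cables, all with entries in $[0,1]$.

We implement each node by applying Lemma 4.3 to $f=\mathrm{Enc}\circ h\circ\mathrm{Dec}$, and we identify the wires along the cables. The result is a pure circuit of fan-out at most two.

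Fix an assignment to this circuit. Each node has its own violated weight $\mu$ and its own random word $\xi$. Define its *received* vectors $R_c$ by decoding $\xi$, and its *sent* vectors $S_c$ by applying $h$ to the received ones.

**Lemma 4.4** (***Cable Distortion***). *Suppose that each node has $\ell\le k$ for every incident cable width $k$. Then every cable $c$ of width $k$ satisfies*
$$\mathbb E\|R_c-\mathbb ES_c\|_\infty\le9k^{-1/4}+2k^{3/4}\big(e_c^{\rm in}+e_c^{\rm out}\big)$$
*for some nonnegative numbers $e_c^{\rm in},e_c^{\rm out}$. At each node, the average of $e_c^{\rm in}$ over incoming cables and the average of $e_c^{\rm out}$ over outgoing cables are both at most $\ell\mu$.*

*Proof.* Let $e_c^{\rm out}$ be the average of the sender's numbers $e_B$ over the bundles of $c$. Let $n_c$ be the expected number of Boolean wires of $c$ that the receiver's word $\xi$ changes. Put $e_c^{\rm in}=(n_c-1)_+/k^6$. The bounds on the averages follow from Lemma 4.3 and the inequality in (5).

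Apart from the changed wires, $\xi$ is a Boolean completion of the cable. Therefore
$$\mathbb E\,\mathbb E_a\Big|\bar\xi_a-\mathbb E\,\overline{\mathrm{Enc}(S_c)}_a\Big|\le2\big(e_c^{\rm in}+k^{-6}+e_c^{\rm out}+k^{-1}\big).$$
Now apply (6), the linearity of $\Lambda$, and the fact that $\Pi$ is nonexpansive in each coordinate. $\square$

## 5 Gap Amplification

Let $d$ and $\eta$ be the constants of Lemma 3.2. The next result reverses that lemma and gains an arbitrarily large factor.

**Theorem 5.1** (***From Systems to Circuits***). *For every $\Gamma\ge1$ there are $C_1$ and $\delta_1>0$ with the following property. From a $d$-sparse system with $n$ variables, one can construct a circuit of fan-out at most two with integer weights of total at most $C_1n$. If $\delta\le\delta_1$, every assignment that violates at most a $\delta$ fraction of the weight yields an $(\eta,\delta/\Gamma)$-solution. The construction and the decoding take polynomial time.*

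### 5.1 The Network

Let $V$ index the variables of the system $G$. Form a symmetric multigraph on $V$ from the supports of $A$ and $A^{\mathsf T}$ together with an expander. Add loops so that the graph is $d_1$-regular and at least half of the edges at each vertex are loops. We take $d_1$ to be an absolute constant and a power of two. The walk matrix $P$ then has norm at most $\lambda$ on vectors of mean zero, for an absolute constant $\lambda<1$.

Decompose the adjacency matrix into $d_1$ permutation matrices. A word $\omega$ over $d_1$ letters then defines a walk from each vertex $v$. Its endpoint is written $v\omega$, and the map $v\mapsto v\omega$ is a permutation.

Let $t$ be a large power of 16, and put
$$T=t^3,\qquad m=t^{32c_0}.$$
Identify the words of length $2T+t$ with the elements of a finite field $\mathbb K$, and fix a set $S\subset\mathbb K$ of size $m$. For $1\le i\le t$, the *$i$th label* of such a walk is its vertex after $T+i$ steps.

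The network has three classes of nodes. There is a *hub* for each $v\in V$. There is a *splitter* and a *collector* for each $(v,\alpha,\beta)\in V\times\mathbb K^2$. They are joined by three kinds of cables.

1. Hub $v$ sends a cable of width $tm$ to each splitter $(v,\alpha,\beta)$. Its coordinates are indexed by pairs $(s,i)\in S\times\{1,\dots,t\}$.
2. For each $s\in S$, this splitter forwards the coordinates $(s,\cdot)$ on a cable of width $t$ to the collector $(v\omega,\alpha,\beta)$, where $\omega=\alpha+\beta s$.
3. Each collector $(v',\alpha,\beta)$ receives exactly one cable for each $s$. It concatenates them and forwards the result to hub $v'$ on a cable of width $tm$.

A *route* $(v,\alpha,\beta,s,i)$ thus uses one coordinate of one cable of each kind and ends at the hub $v'=v\omega$. Its *label* $u$ is the $i$th label of the walk $\omega$ from $v$.

It remains to give the rule of a hub. Hub $v$ forms a vector of *opinions* $X_v\in[0,1]^V$. The entry $X_v(u)$ is the mean of the values that it receives on routes with label $u$, and it is zero if there are no such routes. On every outgoing route with label $u$, the hub sends $G_u(X_v)$.

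Each map $\mathrm{Enc}\circ h\circ\mathrm{Dec}$ consists of a bounded number of layers of fixed affine maps, truncations and comparisons. After denominators are cleared, all integers have $(N+N')^{O(1)}$ bits. Iterated addition, multiplication and comparison have logarithmic depth, so we may take $\Delta=O(\log(N+N'))$.

This is $O(\log t)$ for splitters and collectors, and $O(t^3)$ for hubs. Hubs meet only cables of width $tm$. For large $t$ we therefore have

$$
\ell\le k^{1/8}\qquad\text{whenever a node meets a cable of width }k. \tag{7}
$$

The splitters and collectors are there to ensure (7). A hub is too large to be attached directly to cables of width $t$.

Give each class of nodes total weight $1/3$, shared equally among its members. For fixed $t$ there are only finitely many possible node rules, and there are $O(n)$ nodes. The circuit can therefore be built in polynomial time, and its weights can be rescaled to integers of total at most $C_1n$.

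### 5.2 Soundness

We first show that a small set of cables can affect only a much smaller set of labels.

**Lemma 5.2** (***Sampling***). *Let $t$ be large. Fix one kind of cable, of width $k$, and a set $\mathcal F$ that contains a fraction $\zeta$ of these cables. For a uniformly random route, let $g(u)$ be the probability that it uses a cable of $\mathcal F$, given that its label is $u$. Then*
$$\frac1n\sum_{u\in V}(g(u)-\zeta)^2\le\frac{C\zeta}{k}.$$

*Proof.* The label $u$ of a random route is uniform, and so is its cable $c$ of the given kind. Let $\varphi:V\to\mathbb R$ have mean zero and mean square one. Then
$$\mathbb E\big(\mathbb E[\varphi(u)\mid c]\big)^2=\mathbb E[\varphi(u)\varphi(\tilde u)],$$
where $u$ and $\tilde u$ label two independent coordinates of the same random cable.

If the two coordinates belong to the same walk, at positions $i$ and $\tilde\imath$, their correlation is at most $\lambda^{|i-\tilde\imath|}$. This averages to at most $C/t$, which settles the case $k=t$.

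On a cable of width $tm$, the two coordinates have the same $s$ with probability $1/m$. If $s\ne\tilde s$, the words $\alpha+\beta s$ and $\alpha+\beta\tilde s$ are independent and uniform. The two labels are then reached from the common hub by independent walks of length at least $T$. For cables of the third kind these walks run backward, which makes no difference because $P$ is symmetric. The correlation is at most $\lambda^{2T}\le1/(tm)$.

In all cases, $\mathbb E(\mathbb E[\varphi(u)\mid c])^2\le C/k$. By the Cauchy–Schwarz inequality,
$$\mathbb E[g(u)\varphi(u)]=\mathbb E[\mathbf 1_{\mathcal F}(c)\varphi(u)]\le\sqrt{C\zeta/k}.$$
Take $\varphi$ proportional to $g-\zeta$. $\square$

*Proof of Theorem 5.1.* Put $\sigma=\eta/(22dd_1)$. Fix an assignment that violates at most a $\delta$ fraction of the weight. In each class of nodes, the average of $\mu$ is at most $3\delta$.

**Step 1: Most labels are carried accurately.** Call a cable *damaged* if $2k^{3/4}(e_c^{\rm in}+e_c^{\rm out})>\sigma$. By Lemma 4.4, (7) and Markov's inequality, the fraction of damaged cables of a given kind is
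$$\zeta\le12k^{7/8}\delta/\sigma .$$
Choose $\delta_1$, depending on $t$, so that this is at most $\sigma$.

Call a label $u$ *bad* if, for some kind of cable, more than a $2\sigma$ fraction of the routes with label $u$ use a damaged cable of that kind. By Lemma 5.2 and Chebyshev's inequality, the fraction of bad labels is at most

$$
\sum_{\text{kinds}}\frac{C\zeta}{k\sigma^2}\le C\sigma^{-3}t^{-1/8}\delta. \tag{8}
$$

For a route from $v$ to $v'$ with label $u$, let $Z$ be the value that $v'$ receives. Put $g_u(v)=\mathbb EG_u(X_v)$, where the expectation is over the coins of hub $v$. Splitters and collectors send exactly what they receive. Hence $\mathbb E|Z-g_u(v)|$ is at most the sum of the distortions of the three cables on the route. It is also at most 1.

If $u$ is not bad, averaging over its routes gives, for large $t$,

$$
\mathbb E\big[\,|Z-g_u(v)|\ \big|\ u\,\big]\le27t^{-1/4}+3\sigma+6\sigma\le10\sigma. \tag{9}
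$$

**Step 2: Most opinions agree.** Write $\nu_u=P^T(u,\cdot)$, and decode the assignment as
$$z_u=\sum_v\nu_u(v)\,g_u(v)\in[0,1].$$
The node circuits have bounded size, so $z$ is computable in polynomial time.

Since $P=(I+P')/2$ for a stochastic matrix $P'$, the matrix $P^j$ is a binomial mixture of powers of $P'$. The fair binomial laws with $j$ and $j+1$ trials are within total variation distance $j^{-1/2}$. Hence, for $0\le j\le t$, the law $P^{T+j}(u,\cdot)$ is within $t^{-1/2}$ of $\nu_u$.

Given $u$ and $i$, the endpoints $v$ and $v'$ of a route are independent. Their laws are $P^{T+i}(u,\cdot)$ and $P^{T+t-i}(u,\cdot)$. Given only $u$, the pair $(v,v')$ is therefore within total variation distance $\tau=2t^{-1/2}$ of $\nu_u\otimes\nu_u$. Testing against functions of $v'$ bounded by 1 gives
$$\mathbb E\Big[\,\big|\mathbb E[g_u(v)\mid u,v']-z_u\big|\ \Big|\ u\Big]\le2\tau .$$

The opinion $X_{v'}(u)$ is the mean of $Z$ over the routes with label $u$ that end at $v'$. Combine this with (9), and replace the law of $v'$ by $\nu_u$. For every label $u$ that is not bad, we obtain

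$$
\sum_v\nu_u(v)\,\mathbb E|X_v(u)-z_u|\le10\sigma+3\tau. \tag{10}
$$

**Step 3: Most equations hold.** If $A_{uu'}\ne0$, then $P(u',u)\ge1/d_1$. Thus $\nu_u\le d_1P^{T+1}(u',\cdot)$, and $P^{T+1}(u',\cdot)$ is within $\tau$ of $\nu_{u'}$.

Suppose that no label $u'$ with $A_{uu'}\ne0$ is bad. Then (10) gives
$$|z_u-G_u(z)|\le2\sum_{u':A_{uu'}\ne0}\ \sum_v\nu_u(v)\,\mathbb E|X_v(u')-z_{u'}|\le2dd_1(10\sigma+4\tau).$$
This is at most $\eta$ once $4\tau\le\sigma$.

Each bad label affects at most $d$ equations. By (8), at most a $Cd\sigma^{-3}t^{-1/8}\delta$ fraction of the equations fail. The constants $C$, $d$ and $\sigma$ do not depend on $t$, so this is at most $\delta/\Gamma$ for large $t$. $\square$

### 5.3 Proof of the PCP Theorem

*Proof of Theorem 2.2.* Apply Theorem 5.1 with $\Gamma=2C_0$, and then apply Lemma 3.2. This turns a $d$-sparse system with $n$ variables into a $d$-sparse system with at most $C_0C_1n$ variables.

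Put $\delta_*=\min\{1,\delta_1/C_0\}$. For every $\delta\le\delta_*$, an $(\eta,\delta)$-solution of the new system yields an $(\eta,\delta/2)$-solution of the old one. The parameters $d$ and $\eta$ are unchanged, so the transformation can be repeated.

Start from an instance of Pure-Circuit with unit weights. Lemmas 3.1 and 3.2 give a system of polynomial size and a number $\delta_0$ of inverse polynomial size, with the following property. Every $(\eta,\delta_0)$-solution decodes to an assignment that violates weight less than 1, and hence satisfies all gates.

Apply the transformation $\lceil\log_2(1/\delta_0)\rceil$ times. The size grows by a constant factor each time, so the final system has polynomial size. Any $(\eta,\delta_*)$-solution of it decodes in polynomial time to a solution of the original pure circuit. $\square$

## 6 Concluding Remarks

We proved that approximate fixed points remain PPAD-hard to compute when a constant fraction of the equations may fail. For saddle point problems with decision-dependent distributions, it follows that anchored retraining has the best polynomial-time accuracy up to an absolute constant. This holds for every sensitivity ratio above one, and already for quadratic payoffs with location families.

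Two questions remain. The first is whether the reduction can have quasilinear size. By Section 5.3, it would suffice to construct quasilinear-size instances with $\delta_0=1/\operatorname{polylog}(n)$. The second is to find the best constant in Theorem 2.3, since the one given by our proof is very small.
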